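\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{question}{Question}
\numberwithin{equation}{section}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\HH}{\mathbb{H}^2}

\begin{document}
\title[A Margulis Lemma for $\cC$]{A Sharp Margulis Lemma for the Graphs of Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Curve Graph, Mapping Class Group, Margulis Lemma, Small Cancellation}

\begin{abstract}
Let $S$ be a surface of Euler characteristic $\chi$. We show that the mapping classes which move two vertices $a,b$ of the curve graph by at most $r$ generate a virtually cyclic group as soon as $d(a,b)\geq r\log_2|\chi|+C(r+\log_2|\chi|)$, where $C$ does not depend on $S$. The leading term is asymptotically optimal, including its coefficient. So, unlike the hyperbolicity constant, the Margulis constant of the curve graph cannot be made uniform. The leading term is caused by torsion and disappears in torsion-free subgroups. As an application, there is a universal $N$ such that if $\phi$ is a pseudo-Anosov element of the level $3$ congruence subgroup with translation length at least $\log_2|\chi|$, then the normal closure of $\phi^N$ is free and purely pseudo-Anosov.
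\end{abstract}

\maketitle

\section{Introduction}

Throughout, $S=S_{g,p}$ is an orientable surface of genus $g$ with $p$ punctures and complexity $\xi(S)=3g+p-4\geq1$. Its Euler characteristic is $\chi$ and its mapping class group is $\Mod(S)$. The \textit{curve graph} $\cC(S)$ has a vertex for each isotopy class of essential simple closed curves, and an edge of length one for each disjoint pair. We write $d$ for its metric and $\ell(u)$ for the stable translation length of $u\in\Mod(S)$. Logarithms are to base $2$.

Masur and Minsky \cite{MM} proved that $\cC(S)$ is $\delta$-hyperbolic. Aougab \cite{A} showed that one $\delta$ serves for all surfaces, as did Bowditch \cite{B2}, Clay--Rafi--Schleimer \cite{CRS} and Hensel--Przytycki--Webb \cite{HPW}. Applications to $\Mod(S)$ usually need a second ingredient, namely control of the sets
\[ U_r(a,b)=\{u\in\Mod(S): d(a,ua)\leq r,\ d(b,ub)\leq r\} \]
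when $a$ and $b$ are far apart. For instance, two pseudo-Anosov maps whose axes run together from $a$ to $b$ lie in such a set. Call a subgroup \textit{elementary} if it is finite, or is virtually cyclic and contains a pseudo-Anosov map. The analogue of the Margulis lemma is the answer to the following question.

\begin{question}
How large must $d(a,b)$ be, in terms of $r$ and $S$, for $U_r(a,b)$ to generate an elementary group? Is there an answer that does not involve $S$?
\end{question}

For $\Gamma\leq\Mod(S)$, let $\nu(\Gamma)$ be the largest $n$ for which $\Gamma$ contains finite subgroups $F_0<F_1<\dots<F_n$ with strict inclusions. A finite subgroup has order at most $42|\chi|$, so $\nu(\Gamma)\leq\log|\chi|+6$. If $\Gamma$ is torsion-free then $\nu(\Gamma)=0$. Our main result is:

\begin{theorem}\label{main}
There is $C>0$ such that for every $S$, every $\Gamma\leq\Mod(S)$ and every $r\geq0$, the set $\Gamma\cap U_r(a,b)$ generates an elementary group whenever
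\[ d(a,b)\geq \nu(\Gamma)\,r+C(r+\log|\chi|). \]
\end{theorem}

For $\Gamma=\Mod(S)$ the leading term is $r\log|\chi|$. It cannot be improved:

\begin{theorem}\label{sharp}
For each $k\geq2$, let $S$ be the closed surface with $|\chi|=k2^{k+1}$. There are arbitrarily large $r$, and curves $a,b$ with
\[ d(a,b)\geq r\,(\log|\chi|-\log\log|\chi|-3), \]
such that the group generated by $U_r(a,b)$ contains a non-abelian free group.
\end{theorem}

Bestvina and Fujiwara \cite{BF} proved that $U_r(a,b)$ is finite when $a,b$ are far apart along a pseudo-Anosov axis. Bowditch \cite{B1} proved that the action is \textit{acylindrical}: $|U_r(a,b)|$ is bounded in terms of $r$ and $S$ for all sufficiently distant $a,b$. Webb \cite{W} made this effective, with a bound that is exponential in $\xi$. An exponential bound is too weak to give Theorem \ref{main}, and our main tool is a polynomial one.

\begin{theorem}\label{count}
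There is $C>0$ such that for every $S$ and $r\geq 0$, if $d(a,b)\geq C(r+1)$ then $|U_r(a,b)|\leq C(r+1)|\chi|^{15}$.
\end{theorem}

We have not tried to optimize the exponent, which only affects the constant in Theorem \ref{main}.

Dahmani, Guirardel and Osin \cite{DGO} showed that a suitable power of any pseudo-Anosov map has free, purely pseudo-Anosov normal closure, with an exponent depending on $S$. Theorem \ref{main} gives the following version. It applies in particular to the Torelli group.

\begin{theorem}\label{normal}
There is $C>0$ with the following property. Let $\phi\in\Mod(S)$ be pseudo-Anosov and act trivially on $H_1(S;\mathbb Z/3)$. If $n\geq C(1+\log|\chi|/\ell(\phi))$, then the normal closure of $\phi^n$ in $\Mod(S)$ is free, and its non-trivial elements are pseudo-Anosov. In particular, the exponent is independent of $S$ once $\ell(\phi)\geq\log|\chi|$.
\end{theorem}

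\textbf{How the Margulis Lemma follows from Theorem \ref{count}}

First let $r$ be bounded, and move $a$ and $b$ towards each other in steps of bounded size. The resulting sets have polynomial size, so within $O(\log|\chi|)$ steps one of them has small doubling. The theorem of Breuillard, Green and Tao \cite{BGT} then applies, much as in their generalized Margulis lemma for metric spaces. For large $r$, commutators of elements of $U_r(a,b)$ have bounded displacement, and they lie in an increasing chain of elementary groups. Each strict inclusion of finite groups in the chain uses up a segment of length about $r$. This second step is the mechanism behind Coulon's invariant $\nu$ \cite{Co}, from which we borrow the letter.

Theorem \ref{count} is proved with the unicorn paths of \cite{HPW} and the bicorns of Przytycki and Sisto \cite{PS}. We sort mapping classes into polynomially many types, and show that two of the same type differ by an exact shift of a long piece of a unicorn path.

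Two things remain open. Our constant in Theorem \ref{main} is not explicit, because the one in \cite{BGT} is not. More importantly, we do not obtain a fully uniform statement in the absence of torsion.

\begin{question}
If $\Gamma$ is torsion-free, can $C(r+\log|\chi|)$ be replaced by $C(r+1)$ in Theorem \ref{main}?
\end{question}

\textbf{Organization of the paper.} Section 2 collects the background. Theorem \ref{count} is proved in section 3 for punctured surfaces and in section 4 for closed ones. Section 5 contains the proof of Theorem \ref{main}, section 6 that of Theorem \ref{sharp}, and section 7 that of Theorem \ref{normal}.

\section{Coarse Translations in Uniformly Hyperbolic Graphs}

A constant is \textit{universal} if it depends on nothing, and $C$ denotes a universal constant that may change from line to line. Fix a universal hyperbolicity constant $\delta$ for the curve graphs. We use the following known facts.

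\begin{enumerate}
\item[(A)] \cite[Proposition 3.1]{B2} Suppose each pair of vertices $x,y$ of a connected graph is contained in a connected subgraph $\eta(x,y)$. Suppose that $\eta(x,y)$ has diameter at most $h$ when $d(x,y)\leq1$, and always lies in the $h$-neighborhood of $\eta(x,z)\cup\eta(z,y)$. Then the graph is hyperbolic, and $\eta(x,y)$ is at bounded Hausdorff distance from any geodesic $[x,y]$. Both constants depend only on $h$.
\item[(B)] A pseudo-Anosov map $\phi$ is loxodromic on $\cC(S)$ \cite{MM}, and $\ell(\phi)\geq1/(C\chi^2)$ \cite{GT}. All other mapping classes have bounded orbits.
\item[(C)] \cite{MP} The stabilizer $E(\phi)$ of the pair of fixed points of a pseudo-Anosov map $\phi$ is virtually cyclic. A subgroup that contains $\phi$ and is not contained in $E(\phi)$ contains a non-abelian free group. Two pseudo-Anosov maps have equal or disjoint pairs of fixed points.
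\end{enumerate}

The next lemma is standard.

\begin{lemma}\label{slide}
There is a universal $c\geq1$ with the following property. Let $\gamma:[0,L]\to\cC(S)$ be a geodesic with $L\geq10(s+c)$, and let $w$ move both endpoints by at most $s$. Then there is $\sigma=\sigma(w)\in[-s,s]$ with
\[ d(w\gamma(t),\gamma(t+\sigma))\leq c\quad\text{for } 3s+c\leq t\leq L-3s-c. \]
If $w$ is not pseudo-Anosov, one may take $\sigma=0$.
\end{lemma}

\begin{proof}
Let $\gamma(t_0)$ be a point of $\gamma$ nearest to $x=w\gamma(0)$, and put $\sigma=t_0-d(x,\gamma(t_0))$. Then $t_0\leq2s$ and $|\sigma|\leq s$. Quadrilaterals are $2\delta$-thin, so for $t$ in the given range $w\gamma(t)$ is $2\delta$-close to some $\gamma(t')$, and $t'\geq t_0$. Up to an error depending only on $\delta$, we have $t=d(x,\gamma(t'))=t'-\sigma$. This proves the first claim.

Put $y=\gamma(L/2)$. Up to such errors, $d(y,wy)=|\sigma|$ and $d(y,w^2y)=2|\sigma|$. If $|\sigma|$ is large compared with $\delta$, this makes $w$ loxodromic \cite[Chapitre 9]{CDP}. Otherwise $|\sigma|$ can be absorbed in $c$.
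\end{proof}

\section{Proof of Theorem \ref{count} for Punctured Surfaces}

In this section we prove:

\begin{proposition}\label{punct}
Let $q$ be a puncture of $S$. If $d(a,b)\geq C(r+1)$, then at most $C(r+1)\chi^4$ elements of $U_r(a,b)$ fix $q$.
\end{proposition}

If $u,v\in U_r(a,b)$ send $q$ to the same puncture, then $v^{-1}u\in U_{2r}(a,b)$ fixes $q$. So Proposition \ref{punct} implies Theorem \ref{count} when $p>0$.

\vspace{2mm}
\textbf{Loops and unicorns.} A \textit{loop} is an oriented essential simple arc with both ends at $q$. Let $\cG$ be the graph of loops, in which two loops are adjacent if they are disjoint, or are both disjoint from some essential curve.

Send each loop to an essential boundary curve of a regular neighborhood of its union with $q$. The images of adjacent loops meet at most four times or have a common neighbor. Conversely, any two disjoint curves are both disjoint from some loop. So this map is a quasi-isometry $\cG\to\cC(S)$ with universal constants, and it is coarsely equivariant under the stabilizer of $q$. We may therefore prove Proposition \ref{punct} in $\cG$. For the rest of the section $d$ and $\delta$ refer to $\cG$.

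Realize all loops as geodesics in a complete hyperbolic metric of finite area. A \textit{unicorn} of loops $\alpha,\beta$ is the union of an initial segment of $\alpha$ and an initial segment of $\beta$ which meet only at a common endpoint, the \textit{corner}. We call the segments its $\alpha$-part and $\beta$-part, and orient it to start along $\beta$. Ordering the unicorns by increasing $\beta$-part, or equivalently decreasing $\alpha$-part, gives a path
\[ P(\alpha,\beta)=(\alpha=m_0,m_1,\dots,m_N=\beta) \]
in $\cG$ \cite[Section 3]{HPW}. We use repeatedly the following observation from \cite[Lemma 3.3]{HPW}.

\vspace{1mm}
\noindent$(*)$ \textit{Follow a loop $\zeta$ from $q$ until it first meets a unicorn $m$ of $\alpha,\beta$. If this happens on the $\alpha$-part, we obtain a unicorn of $\alpha,\zeta$ adjacent to $m$, whose $\alpha$-part is contained in that of $m$. The same holds for the $\beta$-part. If it never happens, $\zeta$ is adjacent to $m$.}
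\vspace{1mm}

When $\zeta$ is $\alpha$ or $\beta$, we take the resulting unicorn to be $m$ itself. By $(*)$ and (A), there is a universal $K$ such that $P(\alpha,\beta)$ is within Hausdorff distance $K$ of $[\alpha,\beta]$. A subpath of a unicorn path is a unicorn path or has length two \cite[Lemma 3.5]{HPW}. Hence, after enlarging $K$,
\begin{equation}\label{mono}
d(m_i,m_j)+d(m_j,m_k)\leq d(m_i,m_k)+2K\qquad(i\leq j\leq k).
\end{equation}

Fix an integer $\rho$ of size about $100(r+K+\delta+1)$, and loops $\alpha,\beta$ with $D=d(\alpha,\beta)\geq100\rho$. Put $P=P(\alpha,\beta)$. Let $U$ be the set of mapping classes that fix $q$ and move $\alpha$ and $\beta$ by at most $r$. For $u,v\in U$, the path $P(u\alpha,v\alpha)$ stays within $\rho$ of $\alpha$, and $P(u\beta,v\beta)$ stays within $\rho$ of $\beta$. By thinness of quadrilaterals, $d(m_i,um_i)\leq\rho$ for all $i$.

Choose indices $k'<k$ with $d(m_{k'},\alpha)=d(m_k,\beta)=10\rho$. Let $I$ be the $\alpha$-part of $m_k$, and $I'$ the $\beta$-part of $m_{k'}$. Both $I$ and $I'$ are contained in each of $m_k$ and $m_{k'}$.

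\begin{lemma}\label{rays}
For $u\in U$, the loop $u\beta$ meets $I$. Let $\beta_u$ be its initial segment up to the first point of $I$. Then $\beta_u$ does not cross $I'$, and any two of the segments $\beta_u$ are equal or have disjoint interiors.
\end{lemma}

\begin{proof}
If $u\beta=\beta$, then $\beta_u$ is the $\beta$-part of $m_k$. Otherwise apply $(*)$ to $m_k$ and $u\beta$. Since $m_k$ is far from $P(\beta,u\beta)$, the loop $u\beta$ meets $m_k$, and does so first on $I$. So the interior of $\beta_u$ misses $m_k$. If $\beta_u$ and $\beta_v$ crossed, they would contain a unicorn of $u\beta,v\beta$ disjoint from $m_k$. This is impossible because $d(m_k,\beta)=10\rho$.
\end{proof}

Call $\beta_u$ and $\beta_v$ \textit{parallel} if they are equal, or if together with a subarc of $I$ they bound a triangle in the surface cut along $I$. The triangle has an ideal vertex at $q$ and contains no punctures. The $\beta_u$ are disjoint arcs in the cut surface, so they fall into at most $C|\chi|$ parallelism classes.

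Symmetrically, let $\alpha_u$ be the initial segment of $u\alpha$ up to the first point of $I'$. These segments do not cross $I$, and they fall into at most $C|\chi|$ parallelism classes. Say that $u,v\in U$ have the same \textit{type} if $\alpha_u$ is parallel to $\alpha_v$ and $\beta_u$ is parallel to $\beta_v$. There are at most $C\chi^2$ types.

Call a loop \textit{central} if its distances from $\alpha$ and from $\beta$ both exceed $12\rho$.

\begin{lemma}\label{same}
If $u$ and $v$ have the same type, then the central loops of $uP$ and of $vP$ form the same sequence.
\end{lemma}

\begin{proof}
Let $m\in uP=P(u\alpha,u\beta)$ be central. We first show that its $u\beta$-part is a proper initial segment of $\beta_u$. If not, it meets $I$. Apply $(*)$ to $m$ and $\alpha$. Since $m$ is far from $P(\alpha,u\alpha)$, we get an adjacent unicorn of $\alpha,u\beta$ whose $\alpha$-part lies in $I$. Apply $(*)$ to this unicorn and $\beta$. We get a loop within $2$ of $m$ which lies on $P(\beta,u\beta)$ or equals $m_j$ for some $j\geq k$. By \eqref{mono}, $d(m,\beta)\leq12\rho$, a contradiction. Symmetrically, the $u\alpha$-part of $m$ is a proper initial segment of $\alpha_u$.

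Next we replace $u\beta$ by $v\beta$. Assume $\beta_u\neq\beta_v$, and let $\Delta$ be the triangle between them. It lifts to a convex triangle in $\HH$. The segment $\alpha_u$ does not cross $I$. It cannot start inside $\Delta$ at the ideal vertex, since it could then meet none of $\beta_u,\beta_v,I'$, because geodesics with a common ideal endpoint are disjoint. So each passage of $\alpha_u$ through the interior of $\Delta$ runs from one of $\beta_u,\beta_v$ to the other, except possibly the last, which may end on $I'$. In that case $I'\subset\Delta$.

The corner of $m$ is not on a last passage that ends on $I'$. If it were, $m$ would be homotopic to the union of $\alpha_u$ and an initial segment of $I'$. That loop is adjacent to $m_{k'}$, so it is not central.

The complete passages are disjoint, so they occur in the same order along $\beta_u$ as along $\beta_v$. A passage determines a unicorn exactly when no passage precedes it both in this order and along $\alpha_u$. Therefore sliding the corner of $m$ across $\Delta$ gives a unicorn of $u\alpha,v\beta$. It is homotopic to $m$, and the operation preserves the order of unicorns.

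The same argument with the triangle between $\alpha_u$ and $\alpha_v$ now replaces $u\alpha$ by $v\alpha$. So the sequence of central loops of $uP$ is a subsequence of that of $vP$. By symmetry the two finite sequences are equal.
\end{proof}

\begin{proof}[Proof of Proposition \ref{punct}]
We show that each type has at most $C\rho\chi^2$ elements. Let $\Lambda$ be the smallest interval of indices containing every $i$ for which $m_i$ is at distance at least $16\rho$ from both $\alpha$ and $\beta$. By \eqref{mono}, these distances are at least $15\rho$ for all $i\in\Lambda$.

Fix $v\in U$, and let $u$ have the same type. For $i\in\Lambda$ the loop $um_i$ is central. So Lemma \ref{same} gives $um_i=vm_{\theta(i)}$, with $\theta$ increasing. If $i,i+1\in\Lambda$ and $\theta(i)<j<\theta(i+1)$, then $vm_j$ is within $2K+1$ of $um_i$ by \eqref{mono}. It is then central, contradicting Lemma \ref{same}. Thus $\theta$ is a shift:
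\begin{equation}\label{shift}
um_i=vm_{i+s(u)}\quad\text{and}\quad d(m_i,m_{i+s(u)})\leq2\rho\qquad(i\in\Lambda).
\end{equation}

If $s(u)=s(u')$, then $u^{-1}u'$ fixes two oriented loops that fill $S$. It therefore has finite order and fixes an oriented loop, so it is trivial. Hence $s$ is injective.

Suppose the type has $n+1$ elements with shifts $s_0<\dots<s_n$, where $n\geq1$. Choose two of them, $u$ and $u'$, with $0<e=s(u')-s(u)\leq(s_n-s_0)/n$, and put $w=u^{-1}u'$. By \eqref{shift},
\[ wm_i=m_{i+e}\quad\text{and}\quad d(m_i,m_{i+e})\leq2\rho\qquad\text{whenever } i,i+e\in\Lambda. \]
Take $i$ with $d(\alpha,m_i)=\lfloor D/2\rfloor$, and put $j=i+s_0$. By \eqref{shift} and \eqref{mono}, all loops with index between $i+s_0$ and $i+s_n$ are within $5\rho$ of $m_j$. So these indices lie in $\Lambda$, and $d(m_j,w^nm_j)\leq5\rho$. The translation length of $w$ on $\cG$ is thus at most $5\rho/n$.

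We claim that $w$ is pseudo-Anosov. The orbit of $m_j$ runs through $\Lambda$ in steps of length at most $2\rho$. So it contains loops $x,y,z$, in this order along $P$, with $d(x,y),d(y,z)\geq20\rho$. If $w$ had bounded orbits, it would have an orbit $\langle w\rangle o$ of diameter bounded in terms of $\delta$. Then $x,y,z$ would be at the same distance from $o$, up to that bound. But $y$ is $K$-close to $[x,z]$ and far from its ends, so by thinness of triangles $d(o,y)\leq\max\{d(o,x),d(o,z)\}-10\rho$. This proves the claim, and (B) gives $n\leq C\rho\chi^2$.
\end{proof}

\section{Proof of Theorem \ref{count} for Closed Surfaces}

Now let $S$ be closed, with a fixed hyperbolic metric, and realize curves as geodesics. We will lift the elements of $U_r(a,b)$ to the once-punctured surface, by placing the puncture in a complementary triangle of a lamination.

A \textit{bicorn} of two simple geodesics is a simple closed curve made of one segment of each. It is always essential. We need three facts from \cite[Section 2]{PS}.

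\begin{enumerate}
\item[(B1)] Every bicorn of curves $a,b$ is within a universal distance $K$ of $[a,b]$. (Their Lemmas 2.4 and 2.6 verify the hypotheses of (A).)
\item[(B2)] Suppose a simple geodesic segment crosses a bicorn $\gamma$ at least three times. Then a minimal subsegment with both ends on the same side of $\gamma$ forms, with a subarc of that side, a bicorn that meets $\gamma$ at most twice.
\item[(B3)] Curves that meet at most twice are at distance at most $2$.
\end{enumerate}

Put $U=U_r(a,b)$ and $\rho=100(r+K+\delta+1)$. Assume that $D=d(a,b)$ is at least a large universal multiple of $\rho$.

Among the bicorns of $a,b$ within distance $D/2$ of $a$, choose $m=I\cup\beta$, with $I\subset a$ and $\beta\subset b$, so that $I$ is as short as possible. Since $d(m,b)\geq D/2$, the curve $b$ crosses the interior of $I$. Extending $\beta$ to its next crossing with $I$ gives a bicorn with a shorter $a$-side that meets $m$ at most once. It follows that every bicorn of $a,b$ whose $a$-side lies in $I$, including $m$, is at distance at least $D/2-2$ from $a$.

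Let $\lambda$ be a maximal geodesic lamination whose only closed leaf is $b$, with all other leaves spiralling to $b$. Its complement consists of $4g-4$ ideal triangles. We write $u\lambda$ for the geodesic realization of its image under $u$. Let $J\subset a$ be a closed arc slightly longer than $I$ at both ends. We choose it so that $J\setminus I$ misses $b$, and so that its endpoints lie on no leaf of any $u\lambda$.

\begin{lemma}\label{where}
Let $u,v\in U$.
\begin{enumerate}
\item Every bicorn of a leaf of $u\lambda$ and a leaf of $v\lambda$ is within $\rho$ of $b$.
\item Every bicorn of $J$ and a leaf of $u\lambda$ is at distance at least $D/2-\rho$ from $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose one side of a bicorn $\gamma$ lies in a non-closed leaf of $u\lambda$. That side is disjoint from $ub$. By (B2) and (B3), $\gamma$ is within $2$ of $ub$, or of a bicorn formed by $ub$ and a subarc of the other side.

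For (1), do this to both sides and apply (B1) to $ub,vb$. For (2), do it once, and then apply (B2) with $b$ if $ub\neq b$. We arrive within $4$ of one of the following: $b$, $ub$, a bicorn of $b,ub$, or a bicorn of $a,b$ with $a$-side in $I$. Each of these is at distance at least $D/2-2$ from $a$.
\end{proof}

For $u\in U$, the curve $ub$ crosses $J$. This is clear if $ub=b$. Otherwise, if $ub$ missed $J$, it would cross $\beta$ at least three times, because it is far from $m$. Then (B2) would give a bicorn of $b,ub$ near $m$, contradicting Lemma \ref{where}(1). Consequently every half-leaf of $u\lambda$ crosses $J$ infinitely often.

A \textit{return arc} is a segment of a non-closed leaf of some $u\lambda$, $u\in U$, that meets $J$ exactly in its endpoints. Let $S_J$ be the surface obtained by cutting $S$ along $J$.

\begin{lemma}\label{returns}
The oriented return arcs fall into at most $C\chi^2$ homotopy classes in $S_J$.
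\end{lemma}

\begin{proof}
The interior of a return arc meets $m$ only in $\beta$. By (B2) and Lemma \ref{where}(1), it does so at most twice. If two return arcs crossed twice, they would contain a bicorn meeting $m$ at most four times. That bicorn would be within $6$ of $m$, contradicting Lemma \ref{where}(1). So return arcs pairwise cross at most once. They are essential in $S_J$, since there are no geodesic bigons. By Przytycki's theorem \cite{P}, a family of non-homotopic essential simple arcs that pairwise cross at most once, on a surface of Euler characteristic $-n$, has at most $2n(n+1)$ members.
\end{proof}

Label the three ends of each triangle of $\lambda$. For each $u\in U$, choose a triangle $T_u$ of $\lambda$ whose counterpart in $u\lambda$ contains neither endpoint of $J$. This is possible because there are at least four triangles. Let $T'\subset\HH$ be a lift of the counterpart.

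A lift of $J$ that meets $T'$ crosses it completely, and cuts off one of its vertices $v'_1,v'_2,v'_3$. Let $J_i^1,J_i^2$ be the first two lifts that cut off $v_i'$, counted from the middle of $T'$. The sides of $T'$ contain return arcs from $J^1_1$ to $J^1_2$, from $J^1_1$ to $J^1_3$, and from $J_i^1$ to $J_i^2$ for each $i$. For each $i$ there are two arcs of the last kind, and they are homotopic in $S_J$.

The \textit{type} of $u$ consists of $T_u$ and these five homotopy classes. There are at most $C|\chi|^{11}$ types. The type determines the six lifts $J_i^k$ up to one deck transformation. So for all elements of one type, we may choose the triangles $T'$ to have the same six lifts.

\begin{lemma}\label{pin}
Let $T',T''$ be the triangles chosen for two elements of the same type, and let $y$ be a curve with $d(a,y)\leq D/4$. Then no lift of $y$ has two vertices of $T'$ on one side and two vertices of $T''$ on the other.
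\end{lemma}

\begin{proof}
Suppose a lift $\tilde y$ does. For some $i$, it separates a side of $T'$ ending at $v_i'$ from a side of $T''$ ending at $v''_i$. Both sides cross $J_i^1$ and $J_i^2$, so $\tilde y$ crosses them too. In particular $y\neq a$.

Let $s',s''$ be the segments of these sides between $J_i^1$ and $J_i^2$. With subarcs of $J_i^1$ and $J_i^2$, they bound a quadrilateral $Q$. Since $s'$ and $s''$ project to homotopic arcs in $S_J$, the curve $\partial Q$ is null-homotopic in the complement of all other lifts of $J$. So $Q$ meets no other lift of $J$.

It follows that $\tilde y\cap Q$ projects to an arc of $y$ that meets $J$ only in its endpoints. Closing this arc along $J$ gives $y$ itself or a bicorn of $a,y$. By (B1), the resulting curve is within $D/4+K$ of $a$. But it is homotopic to the bicorn obtained by closing $s'$ along $J$. This contradicts Lemma \ref{where}(2).
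\end{proof}

Let $S^*$ be $S$ punctured at one point. We recall the description of its curves from \cite{KLS,LMS}. The group $\Mod(S^*)$ is the group of all lifts to $\partial\HH$ of elements of $\Mod(S)$. A curve $y$ of $S$, together with a complementary region of its lifts in $\HH$, determines a curve of $S^*$: one places the puncture in that region. This construction is equivariant. Disjoint curves with intersecting regions give disjoint curves of $S^*$. Forgetting the puncture is a $1$-Lipschitz map $\cC(S^*)\to\cC(S)$.

Let $T$ be an ideal triangle, and $y$ a multicurve none of whose lifts ends at a vertex of $T$. Orient each edge of the tree dual to the lifts of $y$ towards the side containing at least two vertices of $T$. No two edges point away from each other, and all but finitely many point towards the center of $T$. So there is a unique region towards which all edges point.

When $y$ is a curve, let $y^T$ be the curve of $S^*$ given by this region. Applying the construction to the union of two disjoint curves shows that $y\mapsto y^T$ preserves disjointness. Also $\tilde u(y^T)=(uy)^{\tilde uT}$ for every lift $\tilde u$ of $u$.

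\begin{proof}[Proof of Theorem \ref{count}]
Fix a type, and a lift $T$ of the corresponding triangle of $\lambda$. For each $u$ of this type, let $\tilde u$ be the lift that takes $T$ to the chosen triangle $T'$. Let $y$ be a vertex of $[a,b]$ at distance $\lfloor D/4\rfloor$ from $a$. Then $d(y,uy)\leq\rho$. By Lemma \ref{pin}, the curves $A=a^{\tilde uT}$ and $Y=y^{\tilde uT}$ do not depend on $u$.

The geodesics $[a,ua]$ and $[y,uy]$ avoid $ub$, so the map $x\mapsto x^{\tilde uT}$ is defined along them. Hence
\[ d(\tilde u(a^T),A)\leq r\quad\text{and}\quad d(\tilde u(y^T),Y)\leq\rho. \]
For $u,v$ of this type, $\tilde v^{-1}\tilde u$ therefore lies in $U_{2\rho}(a^T,y^T)\subset\Mod(S^*)$. Moreover $d(a^T,y^T)\geq\lfloor D/4\rfloor$. By Proposition \ref{punct}, the type has at most $C\rho\chi^4$ elements. Summing over the types gives $|U|\leq C\rho|\chi|^{15}$.
\end{proof}

\section{Proof of the Margulis Lemma}

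We will use the following result. Here $X^n$ is the set of products of $n$ elements of $X$.

\begin{theorem}[{\cite[Corollary 11.2]{BGT}}]\label{bgt}
For each $K\geq1$ there is $K'$ with the following property. Let $G$ be generated by a finite symmetric set $X$ containing the identity. If a finite set $A\subset G$ satisfies $|A^2|\leq K|A|$ and $X^{K'}\subset A$, then $G$ is virtually nilpotent.
\end{theorem}

Theorem \ref{count} also holds when $a,b$ are arbitrary points of the graph, after changing $C$. Let $c$ be the constant of Lemma \ref{slide}. We begin with the case of bounded displacement.

\begin{proposition}\label{small}
There is a universal $C_1$ such that if $d(x,y)\geq C_1\log|\chi|$, then $X=U_{6c}(x,y)$ generates an elementary group.
\end{proposition}

\begin{proof}
Let $K'$ be given by Theorem \ref{bgt} for $K=16$, and put $\rho=6cK'+8c$. Let $x_j,y_j$ be the points of $[x,y]$ at distance $j(6\rho+c)$ from $x$ and from $y$, respectively. Put $A_j=U_\rho(x_j,y_j)$. We only consider $j\leq15\log|\chi|+C$. If $C_1$ is large enough, Lemma \ref{slide} and Theorem \ref{count} apply to each segment $[x_j,y_j]$. In particular $1\leq|A_j|\leq C|\chi|^{15}$.

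\vspace{1mm}
\textbf{Case 1: $\langle X\rangle$ contains no pseudo-Anosov map.}

We claim that $X^{2^j}\subset A_j$. This is clear for $j=0$. If it holds for $j$, each element of $X^{2^{j+1}}$ moves $x_j$ and $y_j$ by at most $2\rho$. By Lemma \ref{slide} with $\sigma=0$, it lies in $A_{j+1}$. If $\langle X\rangle$ were infinite, we would have $|X^n|>n$ for all $n$. This is incompatible with $|X^{2^j}|\leq C|\chi|^{15}$ for the largest $j$ considered. So $\langle X\rangle$ is finite.

\vspace{1mm}
\textbf{Case 2: $\langle X\rangle$ contains a pseudo-Anosov map.}

Elements of $X^{K'}$ move $x$ and $y$ by at most $6cK'$. By Lemma \ref{slide}, $X^{K'}\subset A_j$ for $j\geq1$.

Now apply Lemma \ref{slide} on $[x_j,y_j]$ to the elements $w\in A_j^2$. The numbers $\sigma(w)$ lie in $[-2\rho,2\rho]$, which we divide into $8$ intervals of length $\rho/2$. If $\sigma(w)$ and $\sigma(w')$ lie in the same interval, then $w^{-1}w'$ moves $x_{j+1}$ and $y_{j+1}$ by at most $\rho/2+2c\leq\rho$. Thus $|A_j^2|\leq8|A_{j+1}|$.

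The bound on $|A_j|$ gives some $j\geq 1$ in our range with $|A_{j+1}|\leq2|A_j|$. Then $|A_j^2|\leq16|A_j|$. By Theorem \ref{bgt}, $\langle X\rangle$ is virtually nilpotent. By (C) it is virtually cyclic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\gamma:[0,L]\to\cC(S)$ be a geodesic from $a$ to $b$. Put $X=\Gamma\cap U_r(a,b)$ and $\nu=\nu(\Gamma)$. For $0\leq k\leq\nu+1$ define
\[ I_k=\big[\,5r+c+19ck,\ \ L-5r-c-k(r+19c)\,\big]. \]
Since $\nu\leq\log|\chi|+6$, the hypothesis on $L$ ensures, for $C$ large, that each $I_k$ has length at least $r+70c+C_1\log|\chi|$.

Let $H_k$ be generated by the elements of $\Gamma$ that move every point of $\gamma(I_k)$ by at most $4c$. Then $H_0\leq H_1\leq\dots\leq H_{\nu+1}$, and each $H_k$ is elementary by Proposition \ref{small}.

By Lemma \ref{slide}, each $u\in X$ shifts the middle of $\gamma$ by some $\sigma(u)\in[-r,r]$, with error at most $c$. Its inverse shifts by $-\sigma(u)$. This has two consequences.
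\begin{enumerate}
\item For $u,v\in X$, the commutator $[u,v]$ moves each point of $\gamma(I_0)$ by at most $4c$. So it lies in $H_0$.
\item If $w$ is one of the generators of $H_k$ and $u\in X$, then $uwu^{-1}$ moves each point of $\gamma(I_k+\sigma(u))$ by at most $6c$.
\end{enumerate}

\textbf{Case 1: some $H_k$ contains a pseudo-Anosov map $\phi$.}

Let $u\in X$. The interval $I_k\cap(I_k+\sigma(u))$ has length at least $C_1\log|\chi|$. By (2) and Proposition \ref{small}, $H_k$ and $uH_ku^{-1}$ together generate an elementary group. So $\phi$ and $u\phi u^{-1}$ have the same pair of fixed points, that is, $u\in E(\phi)$. Hence $\langle X\rangle\leq E(\phi)$ is elementary.

\vspace{1mm}
\textbf{Case 2: every $H_k$ is finite.}

By the definition of $\nu$, there is $k\leq\nu$ with $H_k=H_{k+1}$. Let $u\in X$. Replacing $u$ by its inverse if necessary, assume $\sigma(u)\leq0$. If $w$ is a generator of $H_k$, then $uwu^{-1}$ has finite order. By (2) and Lemma \ref{slide}, it moves $\gamma(t)$ by at most $c$ for every $t\in I_k+\sigma(u)$ at distance at least $19c$ from the ends of that interval. These values of $t$ include all of $I_{k+1}$. Thus $uH_ku^{-1}\leq H_{k+1}=H_k$.

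So $X$ normalizes the finite group $H_k$, and by (1) the commutator subgroup of $\langle X\rangle$ lies in $H_k$. If $\langle X\rangle$ contains a pseudo-Anosov map, that map has finitely many conjugates in $\langle X\rangle$. Its centralizer then has finite index, so $\langle X\rangle$ is virtually cyclic by (C). If it contains none, we may take $\sigma(u)=0$ for all $u\in X$. Then $X\subset H_0$, and $\langle X\rangle$ is finite.
\end{proof}

\section{Optimality of the Leading Term}

In this section we prove Theorem \ref{sharp}. We construct an involution that nearly fixes $k-1$ consecutive periods of a pseudo-Anosov axis without preserving the axis.

Let $H=(\mathbb Z/2)^k\rtimes\mathbb Z/k$. It is generated by commuting involutions $w_0,\dots,w_{k-1}$ and an element $\tau$ with $\tau w_i\tau^{-1}=w_{i+1}$, indices being taken mod $k$. Since $w_0$ and $\tau$ suffice to generate it, $H$ is the deck group of a regular cover $S$ of the closed surface of genus $2$. This surface has $|\chi|=k2^{k+1}$, and $H\leq\Mod(S)$.

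Put $G=\langle w_1,\dots,w_{k-1}\rangle$. The surface $S/G$ has genus $2k+1$, and $w_0$ induces an involution of it which acts non-trivially on projective measured laminations. The pairs of fixed points of pseudo-Anosov maps are dense among all pairs. So some pseudo-Anosov map of $S/G$ has a pair that this involution does not preserve. A power of it lifts to a pseudo-Anosov map $\phi$ of $S$ that commutes with $G$. By (C), $\phi$ and $\psi=w_0\phi w_0^{-1}$ have no common fixed point.

In particular, $w_0$ does not fix the repelling point $\phi^-$. On the other hand, $\tau\phi^+$ is fixed by $\tau G\tau^{-1}$, which contains $w_0$. Hence $\tau\phi^+\neq\phi^-$.

For large $n$, put $f=\phi^n\tau$. Then
\begin{equation}\label{lamp}
fw_if^{-1}=w_{i+1}\quad(0\leq i\leq k-2),\qquad fw_{k-1}f^{-1}=\phi^nw_0\phi^{-n}.
\end{equation}
Fix a curve $a$. Put $r=d(a,fa)$ and $b=f^{-(k-1)}a$.

As $n\to\infty$, we have $r\to\infty$, $fa\to\phi^+$ and $f^{-1}a\to\tau^{-1}\phi^-$. The two limits are distinct, so the Gromov product of $fa$ and $f^{-1}a$ at $a$ stays bounded. By the local-to-global principle, for large $n$ the map $f$ is pseudo-Anosov, and $d(a,b)\geq(k-1)(r-C_0)$ with $C_0$ independent of $n$. Thus for large $n$,
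\[ d(a,b)\geq(k-2)r\geq r\,(\log|\chi|-\log\log|\chi|-3). \]
Clearly $f\in U_r(a,b)$. By \eqref{lamp}, $d(b,w_0b)=d(a,w_{k-1}a)$. This number and $d(a,w_0a)$ do not depend on $n$, so $w_0\in U_r(a,b)$ for large $n$ as well.

Suppose that $\langle f,w_0\rangle$ is virtually cyclic. Its quotient by its maximal finite normal subgroup $F$ is infinite cyclic or infinite dihedral. If $w_0$ mapped to a reflection, then $w_0\cdot fw_0f^{-1}=w_0w_1$ would have infinite order, which it does not. So $w_0\in F$. By \eqref{lamp}, $F$ then contains
\[ w_0\cdot\phi^nw_0\phi^{-n}=\psi^n\phi^{-n}. \]
But for large $n$, the maps $\psi^n$ and $\phi^n$ freely generate a free group, so this element has infinite order. Hence $\langle f,w_0\rangle$ is not virtually cyclic, and by (C) it contains a non-abelian free group. This proves Theorem \ref{sharp}. $\Box$

\section{Free Normal Subgroups}

We use the small cancellation theorem of \cite[Sections 5 and 6.2]{DGO} in the following form. There are constants $\kappa$ and $M$, depending only on $\delta$, with this property. Let $h$ be pseudo-Anosov, with $\langle h\rangle$ normal in $E(h)$. Suppose that for every $u\notin E(h)$, the $\kappa$-neighborhoods of the axes of $h$ and $uhu^{-1}$ meet in a set of diameter at most $\Delta$. If $\ell(h)\geq M(\Delta+1)$, then the normal closure of $h$ is a free product of conjugates of $\langle h\rangle$, and its non-trivial elements are loxodromic.

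\begin{proof}[Proof of Theorem \ref{normal}]
Let $\Gamma$ be the kernel of the action on $H_1(S;\mathbb Z/3)$. It is normal and torsion-free \cite{I}. So $\Gamma\cap E(\phi)$ is infinite cyclic and normal in $E(\phi)$. It follows that $\langle\phi^n\rangle$ is normal in $E(\phi)=E(\phi^n)$ for every $n\geq1$.

A point within $\kappa$ of the axis of $\phi$ is moved by at most $r=\ell(\phi)+C$ under $\phi$. The same holds for each conjugate of $\phi$. Suppose that $a$ and $b$ both lie within $\kappa$ of the axes of $\phi$ and $u\phi u^{-1}$, where $u\notin E(\phi)$. Then these two maps lie in $\Gamma\cap U_r(a,b)$, and they generate a group that is not elementary. Since $\nu(\Gamma)=0$, Theorem \ref{main} gives
\[ d(a,b)\leq\Delta:=C(\ell(\phi)+\log|\chi|). \]
The hypothesis on $n$, with a large enough universal constant, gives $\ell(\phi^n)=n\ell(\phi)\geq M(\Delta+1)$. The small cancellation theorem applies to $h=\phi^n$, and loxodromic mapping classes are pseudo-Anosov by (B).
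\end{proof}

\end{document}
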